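\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\fra}{\mathfrak}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\trop}{\operatorname{trop}}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}

\title{Uniform Boundedness of Preperiodic Points over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$ and $f:\bb{P}^N\to\bb{P}^N$ an endomorphism over $K$ of degree $d\geq 2$ prime to $p$. We prove that the number of $K$-rational preperiodic points of $f$ is bounded in terms of $p,N,d$ and $[K:\bb{F}_p(t)]$ alone. This is the Morton--Silverman conjecture over global function fields, in every dimension, for all degrees prime to the characteristic. The main tool is an Arakelov--Green inequality applied to the Hasse derivatives of preperiodic points in an ultraproduct.
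\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a global field and $f:\bb{P}^N_K\to\bb{P}^N_K$ an endomorphism of degree $d\geq2$. For number fields, Morton and Silverman \cite{MS94} conjectured that the number of $K$-rational preperiodic points is bounded in terms of $N$, $d$ and the degree of $K$. The same question makes sense for finite extensions of $\bb{F}_p(t)$. For $N=1$, Yap \cite{Yap25} obtains the bound $O_d(s\log s)$ in both settings (for non-isotrivial maps in the second), where $s$ counts the places of bad reduction. This extends Benedetto's theorem for polynomials \cite{Ben07}. Over function fields, we remove both the dependence on $s$ and the restriction on the dimension.

\begin{theorem}\label{Main}
Let $p$ be a prime, let $N,D\geq1$, and let $d\geq2$ be prime to $p$. There is a constant $C=C(p,N,d,D)$ such that for every field $K$ with $[K:\bb{F}_p(t)]\leq D$ and every endomorphism $f$ of $\bb{P}^N_K$ of degree $d$,
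$$\#\{x\in\bb{P}^N(K)\mid x\text{ is preperiodic}\}\leq C.$$
\end{theorem}

Isotrivial maps are allowed, and constant maps show that $C$ must depend on $p$. The constant is ineffective, and we prove nothing when $p\mid d$. By specialization, the theorem extends to all finitely generated fields of characteristic $p$.

\begin{theorem}\label{Main2}
The same constant bounds the number of preperiodic points in $\bb{P}^N(K^{\perf})$ whenever $K$ has degree at most $D$ over $\bb{F}_p(t_1,\ldots,t_r)$, for any $r$.
\end{theorem}

The unconditional bounds independent of $s$ in the literature concern special families. Over function fields, Doyle--Poonen \cite{DP20} treat $z^d+c$, Doyle--Faber \cite{DF24} treat further one-parameter families, and Ji--Xie \cite{JX26} treat any fixed one-parameter family of complex rational maps. Looper \cite{Loo21} treats polynomials under the $abcd$ conjecture. By Fakhruddin \cite{Fak03}, the conjecture in all dimensions contains the uniform boundedness of torsion on abelian varieties. Looper--Yap \cite{LY26} proved the latter over function fields of characteristic zero, and Gao--Gu \cite{GG26} gave a second proof.

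Let us now explain the proof. We take an ultraproduct of counterexamples, in the spirit of the degenerations in \cite{FG24,Yap25,LY26}, and choose a minimal one. Since the base is $\bb{P}^1$, the Hasse derivatives of a preperiodic point have height comparable to that of $f$. We insert these derivatives into the determinants of Baker \cite{Bak06} and Looper \cite{Loo24}. The outcome is that $f$ acts on the derivatives without ramification. This makes the ramification divisor invariant under differentiation, which contradicts minimality unless that divisor is totally invariant under an iterate of $f$. The use of jets for such questions goes back to Manin, and in characteristic $p$ to Buium--Voloch and Hrushovski. Our dichotomy in Section \ref{sec:jets} is modelled on Pillay--Ziegler \cite{PZ03}.

The remaining case is covered by the following structure theorem. For related results, see Nakayama--Zhang \cite{NZ10} in characteristic zero and Cascini--Meng--Zhang \cite{CMZ20}.

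\begin{theorem}\label{Structure}
Let $V$ be a normal projective variety of positive dimension over an algebraically closed field of characteristic $p$, and let $f$ be a polarized endomorphism of degree prime to $p$. Suppose that every component of the ramification divisor is totally invariant under an iterate of $f$. Then an iterate of $f$ lifts to an endomorphism $f_0$ of a finite cover $V_0$ of $V$ with the following property. There are a semi-abelian variety $G$, an isogeny $g$ of $G$ whose preperiodic points are all torsion, and a non-constant rational map $\alpha:V_0\dashrightarrow G$ with $\alpha f_0=g\alpha$.
\end{theorem}

Its proof uses the structure of contraction groups \cite{GW10,Rei14} and the existence of crystalline companions, for which we cite Kedlaya's preprint \cite{Ked}. We are then left with torsion points of abelian varieties. Here we follow the strategy of \cite{HS88,LY26,GG26}. Deligne's Arakelov inequality fails in characteristic $p$, and we recover it after an inseparable isogeny, using the Harder--Narasimhan techniques of R\"ossler \cite{Ros15,Ros20} and Yuan \cite{Yua21}.

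\section{Ultraproducts and Minimal Counterexamples}

\subsection{Polarized Fields}
A \emph{system} over a field $k$ of characteristic $p$ is an integral projective variety $X$ with an endomorphism $f$ and an ample line bundle $L$ such that $f^*L\simeq L^d$, where $d\geq2$ is prime to $p$. We write $\Phi=f^*$. The map $f$ has degree $d^{\dim X}$, so it is separable. A function field over $k$ with an endomorphism $\Phi$ is \emph{polarized} if it comes from a system. The next proposition is a form of Chow reduction \cite{NZ10}.

\begin{proposition}\label{Polarized}
Let $(X,f,L)$ be a system over a perfect field $k$. The following fields are polarized, with the same $d$:
\begin{enumerate}
\item a finite extension of $k(X)$ to which $\Phi$ extends;
\item $k(Y)$, where $Y\subseteq\operatorname{Hilb}(X)$ is a subvariety with geometrically integral generic member, on which $Z\mapsto f(Z)$ defines a dominant rational self-map;
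\item a $\Phi$-stable subfield of $k(X)$ containing $k$.
\end{enumerate}
Moreover, a regular function field over $k$ that becomes polarized over an extension of $k$ is polarized.
\end{proposition}

\begin{proof}
For (1), take the normalization. For the rest we use one construction. Let $Y$ be normal and projective, with a dominant rational self-map $g$. Let $\mc{Z}\subseteq X\times Y$ be flat of relative dimension $e$, with generically finite Chow map. Suppose that the generic fiber and its pullback by $g$ are integral, and that $f$ maps the first onto the second, necessarily with degree $d^e$. The Deligne pairing $M=\langle L,\ldots,L\rangle_{\mc{Z}/Y}$ is semiample and big, because a power of it defines the Chow map. The projection formula gives $g^*M^{d^e}\simeq M^{d^{e+1}}$ on a model where $g$ is defined. Hence $g$ is a polarized endomorphism of $\operatorname{Proj}\bigoplus_m H^0(M^m)$. This proves (2).

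For (3), let $\mc{K}'\subseteq\mc{K}=k(X)$, and suppose first that the extension is finite. The fields $\mc{K}'\Phi^r\mc{K}$ stabilize and are polarized by (1). So we may assume $\mc{K}=\mc{K}'\Phi\mc{K}$, and comparing degrees gives $\mc{K}=\mc{K}'\otimes_{\Phi\mc{K}'}\Phi\mc{K}$. After flattening, the construction applies with $e=0$. In general, let $\mc{K}''$ be the algebraic closure of $\mc{K}'$ in $\mc{K}^{\perf}$, and let $z$ be the Hilbert point of the locus over $\mc{K}''$ of the generic point of $X$. Then $k(z)^{\perf}=\mc{K}''$, and $k(z)$ is polarized by (2). A Frobenius power of $\mc{K}'$ has finite index in $k(z)$, so we are done by the finite case.

For the last statement, specialize a polarized model to a finite extension of $k$ and apply (3).
\end{proof}

\begin{proposition}\label{Transfer}
Let $(X,f,L)$ be a system and $g$ a finite endomorphism of a variety $Y$. Let $G\subseteq X\times Y$ be a subvariety with $(f\times g)(G)=G$, and let $(x,y)$ be a normal point of $G$ that is isolated in its fiber over $X$. If $x$ is preperiodic, then so is $y$.
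\end{proposition}

\begin{proof}
We may normalize $G$. By going down, if the image of a point under $f\times g$ lies on a curve contracted in $X$, then so does the point. Hence the orbit of $(x,y)$ consists of isolated points of finitely many fibers.
\end{proof}

\subsection{Minimal Counterexamples}\label{sec:minimal}
Fix a non-principal ultrafilter on $\bb{N}$, and let $K^*$ be the ultrapower of $\bb{F}_p(t)$. An object is \emph{internal} if it is given by a sequence. All varieties and morphisms over finite extensions of $K^*$ are internal. Integers are ordinary integers unless stated otherwise, and $O(\cdot)$ and $o(\cdot)$ are taken along the ultrafilter.

On an ultraproduct $\Gamma$ of finite sets, $\Pr$ and $\bb{E}$ denote the uniform probability and the mean. The limit of $\Pr$ extends to a countably additive measure, and every measurable set is internal up to a null set \cite{Loe75}.

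A point is \emph{$*$-preperiodic} if it is an ultraproduct of preperiodic points. A \emph{counterexample} is a system over $K^*$ with a $*$-preperiodic rational point whose orbit is infinite. Applying a power of Frobenius, we may equally allow the base field $(K^*)^{\perf}$.

Until Section \ref{sec:structure} we assume that a counterexample exists. We choose one that minimizes first $n=\dim X$ and then the transcendence degree of a finitely generated field of definition $k_{00}$ of $(X,f,L)$. Let $k_0$ be the algebraic closure of $k_{00}$ in $K^*$, and let $C_\infty=\bigcap_r(K^*)^{p^r}$.

\begin{proposition}\label{Setup}
We may assume that $X$ is geometrically integral and geometrically normal, and that there is an ultraproduct $\Gamma\subseteq X(K^*)$ of finite sets of preperiodic points such that:
\begin{enumerate}
\item $f$ is a measure-preserving bijection of $\Gamma$, up to null sets;
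\item every proper closed subset of $X_{K^*}$ has measure zero;
\item $k_0(x)\not\subseteq C_\infty$ for almost all $x\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma$ be any segment of distinct points of the orbit, of infinite internal length. Then (1) holds. If (2) fails, take a subvariety $Y$ of positive measure and least dimension. Distinct $f^j(Y)$ meet in null sets, so one of them is periodic. It is a counterexample of smaller dimension. Thus (2) holds, and $X$ is geometrically integral. Normalizing over $k_{00}^{\perf}$ and applying Frobenius makes it geometrically normal.

Choose $x\in\Gamma$ generic over $k_{00}$. There is a largest internal power $q$ of $p$ with $k_{00}(x)\subseteq(K^*)^q$. Applying the internal isomorphism $(K^*)^q\simeq K^*$, we may assume $q=1$. Since $f$ is separable, $k_{00}(f^jx)\not\subseteq(K^*)^p$ for every $j\in\bb{N}$. The same then holds on a segment of infinite length, which we take as $\Gamma$.
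\end{proof}

We shall freely replace $f$ by an iterate and $\Gamma$ by an invariant subset of positive measure.

We have $k_{00}\neq\bb{F}_p$, since otherwise all rational preperiodic points lie in $X(\bb{F}_p)$. Let $h\geq1$ be the largest height in a finite set of generators of $k_{00}$. Let $F$ and $F_0$ be the fields of elements of $K^*$ of height $O(h)$ and $o(h)$ respectively. The fields $F$, $F_0$ and $C_\infty$ are algebraically closed in $K^*$. We have $k_0\subseteq F$ and $k_0\not\subseteq F_0$. The usual comparison of canonical and Weil heights shows that all points of $\Gamma$ have height $O(h)$.

\begin{proposition}\label{NoConstants}
There is no non-constant $u\in k_0(X)$ whose values on $\Gamma$ lie almost everywhere in $F_0$, or almost everywhere in $C_\infty$.
\end{proposition}

\begin{proof}
Suppose $u$ exists, and call the field $C$. The closure of the image of $(u,\Phi u,\ldots,\Phi^ru)$ has a dense set of $C$-points, so it is defined over $k_0\cap C$. Hence $k_0(u,\Phi u,\ldots)$ and its endomorphism $\Phi$ are defined over $k_0\cap C$. By Propositions \ref{Polarized} and \ref{Transfer}, this field gives a counterexample. Minimality implies that $k_0$ is algebraic over $k_0\cap C$ and that $k_0(X)$ is algebraic over $k_0(u,\Phi u,\ldots)$. Thus $k_0(x)\subseteq C$ for almost all $x$, which is false for both choices of $C$.
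\end{proof}

\subsection{Exceptional Divisors}
A prime divisor is \emph{exceptional} if it has finitely many iterated preimages. Equivalently, it is totally invariant under an iterate. Images and preimages of non-exceptional divisors are non-exceptional.

\begin{proposition}\label{Units}
Let $\nu$ be a non-exceptional prime divisor of $X_{k_0}$. There is a free subgroup of $k_0(X)^\times$ of infinite rank whose elements have divisors supported on iterated preimages of $\nu$, and in which $\Phi w/w$ is non-constant for every $w\neq1$.
\end{proposition}

\begin{proof}
Choose a non-periodic iterated preimage $\nu_0$ of $\nu$. The divisors $f^{j*}\nu_0$ have no common components. They are all defined over one finitely generated field, over which the class group of $X$ is finitely generated \cite{Kah06}. So the principal divisors in their span form a group of infinite rank, and $f^*-1$ is injective on it.
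\end{proof}

\section{Jets of Preperiodic Points}\label{sec:jets}

\subsection{Types}
The Hasse derivations $\partial_j$ are defined by
$$\sigma(a)=a(t+\eps)=\sum_{j\geq0}\partial_j(a)\eps^j.$$
They act on $K^*$ and on its separable closure, and $\sigma$ fixes exactly the subfield $C_\infty$ of $K^*$. At every place $v$ of $\ovl{\bb{F}}_p(t)$ we have
\begin{equation}\label{eq:derivative}
|\partial_ja|_v\leq\max\{1,|a|_v\}^{j+1}.
\end{equation}
In particular the $\partial_j$ preserve $F$.

Fix affine coordinates on a dense open subset of $X_{k_0}$, and set $\nabla_ax=(\partial_jx)_{j\leq a}$. By Noetherian induction, the distribution of $\nabla_ax$ on constructible sets is a countable sum of masses at the generic points of subvarieties $W$. We call these the \emph{$a$-types}. Each is the closure of a set of $F$-points, so it is geometrically integral and defined over $F$.

Choose a countable field $k_1$ with $k_0\subseteq k_1\subseteq F$ that is stable under the $\partial_j$, is algebraically closed in $K^*$, and is a field of definition for all types. Let $\Gamma_W$ be the set of $x$ for which $\nabla_ax$ is generic in $W$ over $k_1$. For each $a$, these sets have positive measure and partition $\Gamma$ up to a null set. A proper closed subset of $W_{K^*}$ meets $\Gamma_W$ in a null set. The map $f$ permutes the types with finite orbits. Shrinking $\Gamma$, we may assume that there are finitely many $a$-types for each $a$.

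In this section $X$ is regarded over $k_1$, and $\mc{K}=k_1(X)$. A \emph{Galois cover} is the normalization $V$ of $X$ in a finite Galois extension $\mc{K}_V$, together with a lift of $f$ such that $\mc{K}_V=\mc{K}\otimes_{\Phi\mc{K}}\Phi\mc{K}_V$. The ramification divisor of the lift is then Galois invariant and lies over that of $f$. We allow $V=X$.

The preimage $\Gamma_V$ of $\Gamma$ consists of points over the separable closure of $K^*$. Their loci over $k_1$ again give finitely many $a$-types, permuted by $f$. We regard $\mc{K}_V$ inside the ring of functions on $\Gamma_V$ modulo null sets, where $\Phi$ and the $\partial_j$ commute. Let $\mc{E}_a$ be the coherent torsion-free sheaf on $V$ generated by the products
$$1_W\,\partial_{j_1}u_1\cdots\partial_{j_r}u_r,\qquad u_i\in\mc{O}_V,\quad \textstyle\sum j_i\leq a,$$
where $1_W$ is the indicator function of an $a$-type. For a power $q$ of $p$, let $\mc{E}_a^{[q]}$ be generated by the $q$-th powers of these products. Its rank is constant for large $q$. The map
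\begin{equation}\label{eq:pullback}
\Phi:f^*\mc{E}_a^{[q]}\to\mc{E}_a^{[q]}
\end{equation}
is surjective wherever $f$ is \'etale, so it is generically an isomorphism. Since $f^*$ multiplies $L$-degrees by $d$, considering the maximal slope gives:
\begin{equation}\label{eq:slopes}
\text{every subsheaf of }\mc{E}_a^{[q]}\text{ has degree}\leq0.
\end{equation}
We say that $V$ has \emph{unramified jets} if, for all $a$ and all large $q$, the map \eqref{eq:pullback} is an isomorphism at every non-exceptional prime divisor.

\subsection{Unramified Jets}

\begin{proposition}\label{Exceptional}
If a Galois cover $V$ has unramified jets, then every component of the ramification divisor of $f:V\to V$ is exceptional.
\end{proposition}

\begin{proof}
For a prime divisor $\nu$ of $V$ with local ring $O_\nu$, consider the rings
$$B^0_\nu=\bigcup_a\mc{E}_{a,\nu}\subseteq B_\nu=O_\nu^{\perf}\cdot B_\nu^0.$$
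The first is stable under the $\partial_j$, and the second is flat over $O_\nu^{\perf}$. For large $q$, raising to the $q$-th power identifies $O_\nu^{\perf}\mc{E}_{a,\nu}$ with $O_\nu^{\perf}\otimes\mc{E}^{[q]}_{a,\nu}$. So for non-exceptional $\nu$, with $\nu'=f(\nu)$, the hypothesis gives
\begin{equation}\label{eq:cartesian}
B_\nu=O_\nu^{\perf}\otimes_{O_{\nu'}^{\perf}}B_{\nu'}.
\end{equation}
Moreover, the inclusions $\mc{E}_a^{[q]}\subseteq\mc{E}_{a+1}^{[q]}$ and $\mc{E}_a^{[pq]}\subseteq\mc{E}_{pa}^{[q]}$ are saturated at $\nu$. Indeed, torsion in a cokernel would recur at the infinitely many iterated preimages of $\nu$. It follows that $B_\nu$ is the unit ball of a submultiplicative norm on $\mc{K}_VB_\nu$ that extends $|\cdot|_\nu$ and satisfies $|b^p|=|b|^p$.

Suppose that $f$ is ramified along a non-exceptional $\nu$.

\emph{Step 1: there is a nonzero non-unit $s\in O_\nu$ with all $\partial_js$ in the radical of $sB_\nu$.} Let $T=O_\nu\otimes_{O_{\nu'}}O_\nu$, a reduced ring, and let $I$ be the kernel of the multiplication map $\mu$. Since $f$ is separable, some $g\in T$ satisfies $gI=0$ and $s:=\mu(g)\neq0$. Since $I/I^2\neq0$, the element $s$ is not a unit, and the closed point $\fra{m}$ of the diagonal has a generization outside $V(I)$.

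Let $T'=B_\nu\otimes_{B_{\nu'}}B_\nu$. Then $\sigma$ induces a homomorphism $T\to T'[[\eps]]$. Write $\sigma(g)=\sum g_j\eps^j$. From $\sigma(g)\sigma(i)=0$ we get $g_ji^{j+1}=0$ for all $i\in I$, so $g_j$ vanishes outside $V(I)$. By \eqref{eq:cartesian}, the map $\operatorname{Spec}T'\to\operatorname{Spec}T$ is a flat map followed by a homeomorphism. Thus every prime over $\fra{m}$ has a generization outside $V(I)$, and so contains $g_j$. Restricting to the diagonal, every prime of $B_\nu$ containing $s$ contains $\partial_js$.

\emph{Step 2: $\sigma(s)/s\in B_\nu[[\eps]]$.} Suppose that $|\partial_js|>|s|$. By \cite[Theorem 1.3.1]{Ber90}, there is a bounded homomorphism to a complete valued field in which this inequality persists. The image of $\sigma(s)$ is then a nonzero power series with integral coefficients and a zero $\eps_0$ in the open unit disc. Its $i$-th Hasse derivative is the image of $\sigma(\partial_is)$. By Step 1, a power of $\partial_is$ lies in $sB_\nu^0$. Applying $\sigma$, we see that all these derivatives vanish at $\eps_0$, which is absurd.

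\emph{Step 3.} The existence of a nonzero non-unit $s$ as in Step 2 passes to preimages of $\nu$, and it holds for all Galois conjugates of $\nu$. The image of $\nu$ in $X$ is ramified, so it comes from $k_0$. Taking suitable powers in Proposition \ref{Units}, we obtain multiplicatively independent $w_0,\ldots,w_n\in k_0(X)^\times$ such that $c_i=\sigma(w_i)/w_i$ has coefficients in $B_{\nu''}$ for every non-exceptional $\nu''$. At the exceptional divisors the $w_i$ are units. By saturation, any polynomial over $k_1$ in the coefficients of the $c_i$ has a $q$-th power that is a section of some $\mc{E}_a^{[q]}$ outside codimension two.

By \eqref{eq:slopes}, such sections generate a sheaf that is trivial in codimension one. So all linear relations among them over $\mc{K}_V$ come from relations over the constants of $V$.

Let $Y\subsetneq\bb{G}_m^{n+1}$ be the closure of the image of $w=(w_i)$. If $P$ vanishes on $Y$, then $P^\sigma(cw)=0$. Each coefficient of this identity is a linear relation of the kind just discussed. It therefore remains true when $c$ is evaluated at $x$ and $w$ is left free. Thus $c(x)Y=Y^\sigma$ for almost all $x$.

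Hence $c(fx)/c(x)$ lies in the stabilizer of $Y$, which is killed by a non-trivial character. For the corresponding monomial $w'$ in the $w_i$, the non-constant function $\Phi w'/w'$ has values fixed by $\sigma$. This contradicts Proposition \ref{NoConstants}.
\end{proof}

\subsection{A Dichotomy}
Discard the null set of points that fail to have a type for some $a$. For $x\in\Gamma$ put $N_x=k_1(x)^{\perf}$, and let $e(x)$ be the transcendence degree of $\sigma(x)$ over $N_x((\eps))$. We call $x$ \emph{free} if $e(x)=n$.

\begin{proposition}\label{Dichotomy}
If no point of $\Gamma$ is free then, after passing to an iterate and shrinking $\Gamma$, some Galois cover has unramified jets.
\end{proposition}

\begin{proof}
Let $\Omega=(K^*)^{\perf}$ and let $\bb{M}$ be the $\eps$-adic completion of $\Omega(\eps^{1/p^\infty})$. Then $\sigma$ extends to an automorphism of $\bb{M}$ fixing $\eps$. Let $\bb{M}_x$ be the algebraic closure of $N_x((\eps))$ in $\bb{M}$, so that $\bb{M}_{fx}=\bb{M}_x$. The locus $Z_x\subseteq X$ of $x$ over $\sigma^{-1}(\bb{M}_x)$ is geometrically integral of dimension $e=e(x)$, and $Z_{fx}=f(Z_x)$. Let $z$ be its Hilbert point, and let $Y_x$ and $G_x$ be the loci of $z$ and $(x,z)$ over $k_1^{\perf}$.

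There are countably many possibilities for $G_x$. Each occurs on a measurable set: it is expressed by the existence of countably many series coefficients in $k_1(\nabla_ax:a\geq0)^{\perf}$ subject to countably many algebraic conditions, and so defines an analytic subset of the inverse limit of the sets of types. Since $G_x$ determines $G_{fx}$, Poincar\'e recurrence shows that $G_x$ is periodic for almost all $x$. Pass to an iterate that fixes it.

By Proposition \ref{Polarized}, the self-map of $Y_x$ is separable of degree $d^{\dim Y_x}$. Each of the $d^{\dim Y_x}$ preimages of a general member $Z'$ maps onto $Z'$ with degree $d^e$, while a general point of $Z'$ has $d^n$ preimages. Hence $\dim Y_x\leq n-e$. Since $G_x$ dominates $X$, we get $\dim G_x=n$ and $\dim Y_x=n-e$. So $z$ is algebraic over $k_1(x)$, and therefore rational over $\Omega$. If $0<e<n$, Proposition \ref{Transfer} gives a counterexample of dimension $n-e$. Thus $e(x)=0$ almost everywhere.

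A finite extension of $N_x((\eps))$ inside $\Omega((\eps))$ is unramified. So all the $\partial_jx$ lie in one finite extension of $N_x$. After shrinking $\Gamma$ and iterating, the separable part of $k_1(\nabla_ax:a\geq0)$ over $k_1(x)$ is a fixed finite extension $\mc{K}_1$ of $\mc{K}$. It satisfies $\mc{K}_1=\mc{K}\Phi\mc{K}_1$, so its Galois closure defines a Galois cover $V$.

For $y\in\Gamma_V$, all the $\partial_jy$ lie in $k_1(y)^{\perf}$. Hence for large $q$ the summand of $\mc{E}_a^{[q]}$ belonging to a type $W$ has rank one. It contains $\mc{O}_V1_W$, and by \eqref{eq:slopes} it equals $\mc{O}_V1_W$ in codimension one. So $V$ has unramified jets.
\end{proof}

\section{Arakelov--Green Functions}

\subsection{The Basic Inequality}
Places are always taken after extending the constants to $\ovl{\bb{F}}_p$, and a uniformizer $\pi_v$ has $\log|\pi_v|_v=-1$. We may assume that $L$ is very ample. Let $R_m=H^0(X_F,L^m)$ and $R=\bigoplus R_m$. Write $\|s(x)\|_v$ for the canonical metric and $\|s\|_v$ for its supremum over $X(\ovl{K}_v)$. Then $\|\Phi s\|_v=\|s\|_v$. The canonical metric differs from the standard one at $O(h)$ places, by $O(h)$ in total.

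Since $R$ is finite over $\Phi R$, the space $R_m$ is spanned by products of $O(\log m)$ factors $\Phi^jr$, with $r$ in a fixed finite set. As in \cite{Bak06,Loo24}, we obtain a \emph{good basis} of $R_m$ whose members satisfy
\begin{equation}\label{eq:goodbasis}
\sum_v\log^+\|s\|_v\leq C_0h\log m\qquad(m\geq2).
\end{equation}
They have norm at most $1$ outside a fixed set of $O(h)$ places.

\begin{proposition}\label{Green}
Let $\psi_1,\ldots,\psi_k:\Gamma\to K^*$ be internal functions such that $\sum s_i\psi_i$ vanishes only on a null set, for every nonzero $(s_i)\in R_m^k\otimes K^*$. Let $E_v(x)\geq\max_i\{1,|\psi_i(x)|_v\}$ and $H=\max_x\sum_v\log E_v(x)$, and let $\theta>0$ be real. Suppose that we are given internally, for $v$ in a set $S$, a number $g_v\geq0$, a set $\Gamma_v\subseteq\Gamma$ and a subspace $U_v$ of $R_m^k$ over a complete extension of $K_v$, such that
$$\Big\|\sum s_i\psi_i(x)\Big\|_v\leq e^{-g_v}E_v(x)\max_i\|s_i\|_v\quad\text{for }(s_i)\in U_v,\ x\in\Gamma_v,$$
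$$\Pr(\Gamma_v)+\dim U_v/\dim R_m^k\geq1+\theta.$$
Then $\theta\sum_{v\in S}g_v\leq2(C_0h\log m+H)$.
\end{proposition}

\begin{proof}
Let $b_1,\ldots,b_r$ be the basis of $R_m^k$ formed from a good basis, evaluated at points through $\psi$. Define the Arakelov--Green function
$$G_v(x_1,\ldots,x_r)=-\log\|\det(b_i(x_j))\|_v+\sum_i\log\|b_i\|_v+\sum_j\log E_v(x_j)\geq0.$$
For almost all tuples the determinant is nonzero. The $x_j$ have canonical height zero, so the product formula gives $\sum_vG_v\leq r(C_0h\log m+H)$.

For $v\in S$, pass to an almost orthogonal basis containing a basis of $U_v$, and expand the determinant. Each term has at least $\#\{j\mid x_j\in\Gamma_v\}+\dim U_v-r$ factors that gain $e^{-g_v}$. So the mean of $G_v$ over the tuples with nonzero determinant is at least $r\theta g_v/2$.
\end{proof}

Unless stated otherwise we take $k=1$ and $\psi_1=E_v=1$. Note that the proof uses only \eqref{eq:goodbasis} and the product formula. It therefore holds over any ultraproduct of function fields, for any system defined over the elements of height $O(h)$.

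\subsection{Concentration}
A \emph{weight} is an internal function $\lambda_v\geq0$ that is supported on $O(h)$ places and has sum $O(h)$. An internal function $\phi(v,x)$ is \emph{sparse} if
$$\sum_v\bb{E}\min\{\lambda_v,|\phi(v,x)|\}=o(h)\quad\text{for every weight }\lambda.$$

\begin{proposition}\label{Concentration}
Suppose that $\Gamma$ has a free point. For every nonzero $s\in R_c$, the difference between $\log\|s(x)\|_v$ and its median over $\Gamma$ is sparse.
\end{proposition}

\begin{proof}
Suppose not. Then there are a real $\theta>0$, a set $S$ of $O(h)$ places, and numbers $a_v$ and $\delta_v>0$ with $\sum_S\delta_v\geq\theta h$, such that for $v\in S$ both of the sets
$$\Gamma_v^-=\{\log\|s(x)\|_v\leq a_v-2\delta_v\},\qquad\Gamma_v^+=\{\log\|s(x)\|_v\geq a_v+2\delta_v\}$$
have probability at least $\theta$.

\emph{Step 1.} Fix $l$ with $\dim R_{lj}\geq(1-\theta/4)\dim R_{(l+c)j}$ for large $j$. Choose a basis of $R_{lj}\otimes K_v$ that is orthogonal for both norms $\|u\|_v$ and $\|s^ju\|_v$. Let $U_j^+$ be spanned by the basis vectors with $\|s^ju\|_v\geq e^{j(a_v+\delta_v)}\|u\|_v$, and $U_j^-$ by those with $\|s^ju\|_v\leq e^{j(a_v-\delta_v)}\|u\|_v$.

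On the span of the basis vectors outside $U_j^+$, we have $\|u(x)\|_v\leq e^{-j\delta_v}\|u\|_v$ for $x\in\Gamma_v^+$. On the span of those outside $U_j^-$, we have $\|s^ju(x)\|_v\leq e^{-j\delta_v}\|s^ju\|_v$ for $x\in\Gamma_v^-$. Proposition \ref{Green} therefore shows that
\begin{equation}\label{eq:dimensions}
\dim U_j^\pm\geq\tfrac{\theta}{4}\dim R_{lj}
\end{equation}
outside a subset of $S$ on which $\sum\delta_v=O(h\log j/j)$.

\emph{Step 2.} Fix a large $j$, put $m=(l+c)j$, and let $s_1,\ldots,s_r$ be a good basis of $R_m$. We evaluate sections using trivializations of the fibers. At a free point $x$, the series $\sigma(s_i(x))$ are linearly independent over $N_x((\eps))$. By completeness there is an integer $b$ such that every combination with primitive coefficient vector in $N_x[[\eps]]^r$ has order at most $b$.

Let $Q$ be a power of $p$. Since $N_x$ is perfect, separating exponents modulo $Q$ shows that every primitive combination of the $\sigma(s_i(x))^Q$ has order at most $Qb$.

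Put $J=Qj(b+1)$ and $m'=lJ$, and let $s'_1,\ldots,s'_{r'}$ be a good basis of $R_{m'}$. The $rr'$ products $s'_{i'}\,\sigma(s_i)^Q$ have the same property over $k_1[[\eps]]$ at $x$. Hence they have it over $K^*[[\eps]]$ as functions on the $b$-type of $x$. Putting them in Smith normal form, we can choose $rr'$ points $x_\mu\in\Gamma$ such that the square matrix
$$\mc{M}=\big(s'_{i'}(x_\mu)\,\sigma(s_i(x_\mu))^Q\big)$$
has all its elementary divisors dividing $\eps^{Qb}$. The leading coefficient $\mc{D}$ of $\det\mc{M}$ then depends only on $\mc{M}$ modulo $\eps^{Qb+1}$. It is a nonzero element of $\bigotimes_\mu L^{m'+Qm}_{x_\mu}$, so $\sum_v\log\|\mc{D}\|_v=0$.

\emph{Step 3.} At a place $v$, trivialize the fibers of $L^m$ and $L^{m'}$ by vectors of norm in $[1,e)$. If $\|u\|_v,\|u'\|_v\leq1$, then the row $u'\sigma(u)^Q$ has integral coefficients by \eqref{eq:derivative}.

Now let $v\in S$ satisfy \eqref{eq:dimensions} for both $j$ and $J$. Take $u\in s^jU_j^+$ and $u'\in U_J^-$, each of norm at most $1$, and put $\rho=\max\{1,\|s(x)\|_ve^{\delta_v-a_v}\}$. Then for every $x\in\Gamma$,
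$$\|u'(x)\|_v\leq\rho^{-J},\qquad\|u(x)\|_v\leq e^{-2j\delta_v}\rho^j.$$
By \eqref{eq:derivative} and the choice of $J$, the row $u'\sigma(\pi_v^{-\lfloor2j\delta_v\rfloor}u)^Q$ is still integral modulo $\eps^{Qb+1}$.

Compute $\mc{D}$ in orthogonal bases containing bases of $s^jU_j^+$ and $U_J^-$. A proportion at least $\theta^2/32$ of the rows gain a factor $e^{-Q\lfloor2j\delta_v\rfloor}$. For large $j$, the places in question have $\sum\delta_v\geq\theta h/2$. The changes of basis are controlled by \eqref{eq:goodbasis}, and rounding costs $O(Q)$ per row at $O(h)$ places. Summing over all $v$ and dividing by $rr'$, we get
$$0\leq O\big(h(\log m'+Q\log m)\big)-\tfrac{\theta^3}{32}Qjh,$$
with implied constant independent of $j$ and $Q$. This is false for $j$ large and then $Q$ large.
\end{proof}

\subsection{The Free Case}

\begin{proposition}\label{Free}
If $\Gamma$ has a free point, then $X$ has unramified jets.
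\end{proposition}

\begin{proof}
Let $q$ be large, and let $\mc{E}$ be the summand of $\mc{E}_a^{[q]}$ belonging to a type $W$. It suffices to treat $\mc{E}$ and an iterate of $f$ fixing $W$. We replace $\Gamma$ by $\Gamma_W$. The conclusion of Proposition \ref{Concentration} remains true there.

Write $\int\phi$ for the limit of $h^{-1}\sum_v\bb{E}\phi(v,x)$, and ignore functions with $\int|\phi|=0$. For every nonzero rational section $s$ of a power of $L$, we can write
$$\log\|s\|=a(s)+\phi(s),$$
where $a(s)$ depends only on $v$ and is bounded by a weight, and $\phi(s)$ is sparse. A sparse function bounded by a weight is negligible. So the decomposition is unique, it is additive in $s$, and $\phi(s)\leq0$ when $s$ is regular. We also have $a(\Phi s)=a(s)$ and, by the product formula, $\int\phi(s)=-\int a(s)$.

Let $\psi_1,\ldots,\psi_k$ be a basis of the generic fiber of $\mc{E}$. Since $q$ is large, the $\psi_i^Q$ are independent for every power $Q$ of $p$. Write $\Phi^r\psi=A_r\psi$, $u=\det A_1$, and $u_r=\det A_r=\prod_{j<r}\Phi^ju$.

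\emph{Step 1: $a(u)\leq0$.} Let $\alpha$ be a nonzero entry of $A_r$. Write its row as $(t_1/t_0,\ldots,t_k/t_0)$ with $t_i\in R_c$, and say $\alpha=t_1/t_0$. We apply Proposition \ref{Green} to the $\psi_i^Q$, with
$$m=2cQ,\qquad U_v=\{(st_i^Q)_i\mid s\in R_{cQ}\otimes K_v\},$$
$$E_v(x)=\max_i\{1,|\psi_i(x)|_v,|\psi_i(f^rx)|_v\}^Q.$$
Here $H=O(Qh)$ with a constant independent of $r$, and
$$\Big\|\sum st_i^Q\psi_i^Q(x)\Big\|_v\leq|\alpha(x)|_v^{-Q}E_v(x)\|st_1^Q\|_v.$$
At places where $a(\alpha)>0$, take $\Gamma_v=\{\log|\alpha|_v\geq a(\alpha)/2\}$ and $g_v=Qa(\alpha)/2$. For large $Q$, the space $U_v$ has relative dimension at least $2^{-n-1}/k$. By sparseness, $\Pr(\Gamma_v)\geq1-2^{-n-2}/k$ outside a set of places on which $a(\alpha)$ has sum $o(h)$. Letting $Q\to\infty$ gives a bound for $\int a(\alpha)^+$ that is independent of $r$. Since $ra(u)=a(u_r)\leq k\sum_\alpha a(\alpha)^+$, the claim follows.

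\emph{Step 2.} Let $E\geq0$ be the divisor of the determinant of $f^*\mc{E}\to\mc{E}$, and put $E_r=\sum_{j<r}f^{j*}E$. If $\delta$ is the divisor of $\psi_1\wedge\cdots\wedge\psi_k$, then $\dv u_r=E_r+f^{r*}\delta-\delta$. Choose a section $s_0$ with $\dv s_0\geq\pm\delta$. Then $\tau_r=u_rs_0\Phi^rs_0$ is a regular section with $\dv\tau_r\geq E_r$, and Step 1 gives
$$\textstyle\int\phi(\tau_r)\geq2\int\phi(s_0).$$

Suppose that $E$ has a non-exceptional component. It lies in the ramification locus, so it comes from $k_0$. Let $w\neq1$ be given by Proposition \ref{Units}. There are integers $b,l$ with $\sum_{j<r}|\dv\Phi^jw|\leq bE_{r+l}$ for all $r$. Thus $\tau_{r+l}^b\prod_{j<r}(\Phi^jw)^{\pm1}$ is regular for every choice of signs, and hence
$$\sum_{j<r}|\phi(\Phi^jw)|\leq-b\,\phi(\tau_{r+l}).$$
Integrating and letting $r\to\infty$ gives $\phi(w)=0$. So $\int|\log|\Phi w/w||=0$, which means that $\Phi w/w$ has almost all its values in $F_0$. This contradicts Proposition \ref{NoConstants}.
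\end{proof}

\section{Endomorphisms with Exceptional Ramification}\label{sec:structure}
We now prove Theorem \ref{Structure}. If $\nu$ is a totally invariant divisor of a normal system, then comparing degrees gives $f^*\nu=d\nu$. The residue extension has degree prime to $p$, so $f$ is tamely ramified along $\nu$.

We use the following form of Deligne's conjecture, due to Lafforgue, Deligne, Abe and Kedlaya \cite[Theorem 0.1.1]{Ked}. Consider an irreducible $\ell$-adic local system with determinant of finite order, on a smooth variety over a finite field. Its Frobenius polynomials have coefficients in a number field. Their roots have complex absolute value $1$ and are units away from $p$. For each place above $p$, there is an overconvergent $F$-isocrystal with the same Frobenius polynomials.

\begin{proposition}\label{Solvable}
Let $(V,f,L)$ be a normal, geometrically integral system over a finite field. Let $\rho$ be an $\ell$-adic local system on a dense open subset, where $\ell\neq p$, such that $f^*\rho\simeq\rho$ generically. Then the monodromy group of $\rho$ is virtually solvable.
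\end{proposition}

\begin{proof}
Let $H$ be the Zariski closure of the monodromy group, and let $\mc{W}$ be the adjoint representation on the Lie algebra of $H$ modulo its radical. Then $f^*\mc{W}\simeq\mc{W}$, and the constituents of $\mc{W}$ have determinants of finite order. It suffices to show that the Frobenius eigenvalues on a dense open set are units above $p$. Indeed, they are then roots of unity of bounded degree, so Chebotarev's theorem makes the monodromy of $\mc{W}$ finite, and $\mc{W}=0$.

Fix a place above $p$. On a dense open set $U$, the companion $F$-isocrystal has a slope filtration \cite{Kat79}. Let $i$ be the rank of its first step. The determinant of this step is a constant twist of a unit-root isocrystal. So there is a continuous $p$-adic character $\chi$ of the Weil group of $U$ whose value at each Frobenius element is the product of the $i$ eigenvalues of least valuation. By Chebotarev's theorem, $f^*\chi=\chi$.

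We claim that $\chi$ has finite geometric image. Otherwise it yields a surjection $\chi':\pi_1(U_{\ovl{\bb{F}}_p})\to\bb{Z}_p$ that is invariant under $f$ and under Frobenius. If $\chi'$ ramifies along a divisor $\nu$, then the inertia group has infinite image, so $\chi'$ ramifies along all iterated preimages of $\nu$. Thus $\nu$ is exceptional, and we may assume it is totally invariant. By tameness, $f^*$ multiplies the Swan conductor of each finite quotient of $\chi'$ by $d$. These conductors therefore vanish, which is a contradiction. So $\chi'$ is unramified in codimension one. By Bertini's theorem it stays surjective on some smooth complete curve in the smooth locus of $V$. This contradicts class field theory, and the claim follows.

Hence $\chi^a=c^{\deg}$ for some $a\geq1$ and some algebraic number $c$ that is a unit away from $p$. At every Frobenius element, $c^{\deg}$ is an eigenvalue of the $a$-th power of its action on $\bigwedge^i\mc{W}$. So the algebraic monodromy group of $\mc{W}\oplus c^{\deg}$ is finite over that of $\mc{W}$, and its identity component is semisimple. Thus $c$ is a root of unity and the least slope is zero. As $\det\mc{W}$ has finite order, all slopes are zero.
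\end{proof}

\begin{proof}[Proof of Theorem \ref{Structure}]
We may work over the algebraic closure of a finitely generated field. After iterating, the reduced ramification divisor $D$ has totally invariant components. Let $U=V_{\mathrm{sm}}\setminus D$. By purity, $f^{-1}(U)\to U$ is finite \'etale. So $f^{-1}(U)\subseteq U$, with complement of codimension at least two. Periodic points are dense \cite{Fak03}, so we may assume that $f$ fixes a point $o\in U$.

Let $\pi$ be the quotient of $\pi_1(U,o)$ classifying the covers that are tame along $D$. It is a quotient of the tame fundamental group of a generic curve section, so it is topologically finitely generated. The map $\varphi=f_*$ is an injective endomorphism of $\pi$, and its image has index $d^{\dim V}$. By Reid \cite{Rei14}, building on Gl\"ockner--Willis \cite{GW10},
$$\pi=N\rtimes Q,\qquad N=\{\gamma\mid\varphi^r\gamma\to1\},\qquad Q=\bigcap_r\varphi^r\pi.$$
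Moreover $N$ is open in the product of a group of finite exponent and finitely many torsion-free nilpotent compact $\ell$-adic Lie groups, for various primes $\ell$.

\emph{Step 1: $N$ is not a torsion group.} Suppose $D\neq\emptyset$. Let $\ell\mid d$, and let $\gamma$ generate the pro-$\ell$ inertia along a component of $D$. Then $\varphi\gamma$ is conjugate to $\gamma^d$, so $\gamma\in N$. The covers $f^r$ show that $\gamma$ has infinite order.

If $D=\emptyset$, apply this to the natural lift of $f$ to $\bb{P}(\mc{O}\oplus L)$. The resulting group $\widehat\pi$ is a central extension of $\pi$ by the inertia group of the zero section. If $N$ were torsion, the $\ell$-adic factor of $\widehat N$ would be $\bb{Z}_\ell$, with trivial action of $\widehat\pi$. We would get a homomorphism $\widehat\pi\to\bb{Z}_\ell$ that is nonzero on $\gamma$. The Gysin sequence rules this out, because $L$ has nonzero degree on a complete curve in $U$.

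So for some $\ell$, the largest torsion-free abelian pro-$\ell$ quotient $\Lambda$ of $N$ is nonzero of finite rank. As $\varphi$ contracts $\Lambda$ with index dividing $d^{\dim V}$, we have $\ell\mid d$. Conjugation gives $\rho:\pi\to\operatorname{GL}(\Lambda)$ with $\rho\circ\varphi=\varphi\rho\varphi^{-1}$ on $\Lambda\otimes\bb{Q}_\ell$.

\emph{Step 2: $\rho(\pi)$ is virtually solvable.} Spread $(V,f,L,D,o)$ out over a smooth variety $S$ over a finite field, so that $f^{-1}(U_S)\subseteq U_S$ is finite \'etale over $U_S$. The Galois group of the function field of $S$ acts on $\pi$ through $o$ and commutes with $\varphi$. So $\rho$ extends to the fundamental group of the generic fiber. That group acts on $\varprojlim f^{-r}(o)=\pi/Q=N$ by automorphisms followed by translations, and this action determines $\rho$. Hence $\rho$ factors through $\pi_1(U_S)$.

A compact $\ell$-adic Lie group has open Frattini subgroup. So the geometric monodromy group of a general closed fiber is still $\rho(\pi)$, and Proposition \ref{Solvable} applies.

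\emph{Step 3.} The group $\pi$ surjects onto $\Lambda\rtimes\rho(\pi)$. Let $\pi_0$ be the preimage under $\rho$ of a small characteristic open subgroup of $\rho(\pi)$. It is $\varphi$-stable. It surjects onto $\bb{Z}_\ell$, through $\Lambda$ if $\rho(\pi)$ is finite and by Step 2 otherwise. Let $U_0\to U$ be the corresponding cover and $V_0$ the normalization of $V$ in it. Then $f$ lifts to $f_0:V_0\to V_0$.

Since $H^1(U_0,\bb{Q}_\ell)\neq0$, the generalized Albanese map $\alpha:U_0\to G$ to a semi-abelian variety is non-constant. The map $f_0$ induces $g:G\to G$, an isogeny $g_0$ followed by a translation. If some $g_0^r-1$ were not an isogeny, then $g^r$ would act by a translation on a nonzero quotient of $G$. This would give a non-trivial subfield of the function field of $V_0$ on which $\Phi^r$ has degree one, contrary to Proposition \ref{Polarized}. So $g$ has a fixed point. Taking it as the origin, all preperiodic points of $g$ are torsion.
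\end{proof}

\section{Torsion Points of Abelian Varieties}

\subsection{Heights and Isogenies}
Let $K$ be the function field of a smooth projective curve $B$ over $\ovl{\bb{F}}_p$. Let $A/K$ be semistable of dimension $g$, with set of bad places $S$, and put
$$\kappa=\max\{0,\deg\Omega_B(S)\}.$$
Let $\fra{l}_A$ be the Lie algebra of the semi-abelian model, $\omega_A$ its dual, and $h(A)=\deg\omega_A$. We recall that $h(A)=h(A^\vee)\geq0$, and that there is a functorial Kodaira--Spencer map $\omega_A\to\fra{l}_{A^\vee}\otimes\Omega_B(S)$ \cite{FC90,MB85}. Let $\mathrm{Fr}$ be the Frobenius of $B$. If $M$ is semistable of rank at most $g$, then the slopes of $\mathrm{Fr}^*M$ lie within $(g-1)\kappa$ of $p\mu(M)$ \cite{Sun99}.

\begin{proposition}\label{Szpiro}
There is a canonical purely inseparable isogeny $A'\to A$, bijective on $K$-points, with $h(A')\leq3g^2p^g\kappa$.
\end{proposition}

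\begin{proof}
We begin with three observations.

(a) A subbundle $\fra{n}\subseteq\fra{l}_A$ that is stable under the $p$-th power map defines a subgroup $N$ of height one. For $A_1=A/N$, the maps $A\to A_1\to A^{(p)}$ give an exact sequence
$$0\to\fra{l}_A/\fra{n}\to\fra{l}_{A_1}\to\mathrm{Fr}^*\fra{n}\to0.$$
So $h(A_1)=h(A)-(p-1)\deg\fra{n}$.

(b) The kernel of $\fra{l}_{A_1^\vee}\to\fra{l}_{A^\vee}$ embeds in $\fra{n}^\vee$. Generically this is the inclusion $\operatorname{Hom}(N,\bb{G}_a)\subseteq\fra{n}^\vee$ given by the Weil pairing. It is regular everywhere, because the Poincar\'e biextensions extend to the semi-abelian models.

(c) Let $\chi:A'\to A$ be an isogeny with kernel of height one, and let $\fra{g}=\ker d\chi$. If $\mu_{\max}(\mathrm{Fr}^*\fra{g})<-\kappa$, then $\chi$ is bijective on $K$-points (compare \cite{Ros15}). Indeed, a point of $A(K)$ has a unique preimage $P\in A'(K^{1/p})$. Pulling back invariant forms along $P$ gives a map $\mathrm{Fr}^*\fra{g}^\vee\to\Omega_B(S)$. The poles are logarithmic because, in the Raynaud uniformization, $P$ is an integral point times a point of a torus. This map is zero by slopes, so $P$ is rational over $K$.

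Suppose first that $\mu=\mu_{\max}(\fra{l}_{A^\vee})>2g\kappa$, and let $\fra{n}\subseteq\fra{l}_{A^\vee}$ be the maximal destabilizing subbundle. Then $\mu_{\min}(\mathrm{Fr}^*\fra{n})>\mu$, so the $p$-th power map vanishes on $\fra{n}$. Thus $N\subseteq A^\vee$ and its Cartier dual both have height one. Put $A'=(A^\vee/N)^\vee$. By (a), $h(A')<h(A)$. By (b) and (c), $A'(K)=A(K)$.

Now suppose that $\mu_{\max}(\fra{l}_{A^\vee})\leq2g\kappa$ and $\mu_{\max}(\omega_A)>3gp^g\kappa$. Then some nonzero step $M$ of the Harder--Narasimhan filtration of $\omega_A$ satisfies
$$\mu_{\min}(M)>p\max\{0,\mu_{\max}(\omega_A/M)\}+3g\kappa.$$
There is no nonzero map $M\to\mathrm{Fr}^*(\omega_A/M)$, so $\fra{n}=(\omega_A/M)^\vee$ is stable under the $p$-th power map. Form $A_1$ as in (a). Its Kodaira--Spencer map kills the image of $\omega_{A^{(p)}}$, so it factors through $M$. By (b) and slopes, it is zero.

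A derivation $d/dt$ of $K$ therefore lifts to $A_1$, and we may choose the lift tangent to the zero section. Its $p$-th power is a vertical vector field vanishing at the origin, so it is zero. By Cartier descent $A_1=A'^{(p)}$, and $A_1\to A^{(p)}$ is the Frobenius twist of an isogeny $\chi:A'\to A$ with kernel of height one. Here $\mathrm{Fr}^*\fra{g}=M^\vee$, so (c) gives $A'(K)=A(K)$. By (a),
$$h(A')=h(A_1)/p=h(A)-(1-1/p)\deg M<h(A).$$

Heights are non-negative integers, so after finitely many steps we reach $\mu_{\max}(\omega)\leq3gp^g\kappa$. Taking the smallest $M$ each time makes the construction canonical.
\end{proof}

\subsection{Theta Functions}
We recall the Fourier expansion of non-archimedean theta functions \cite{BL91,FRSS18,dJS22}. Let $X/K_v$ be a semistable abelian variety, and let $L$ be symmetric and ample, with $h^0(L)=\delta$. The skeleton of $X$ is a flat torus $\Sigma=\bb{R}^r/Y$, where $r$ is the toric rank. There is a lattice $Y'\supseteq Y$ of index dividing $\delta$, with $\langle Y,Y'\rangle\subseteq\bb{Z}$. The homomorphism $\trop:X(\bb{C}_v)\to\Sigma$ maps $X[k]$ onto $\Sigma[k]$, and
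$$\langle y,\trop x\rangle\in\bb{Z}\quad\text{for }y\in Y,\ x\in X(K_v).$$
The space $H^0(X_{\bb{C}_v},L^m)$ is a direct sum of subspaces $R_{m,a}$ of equal dimension, indexed by a coset $\Xi_m\subseteq\Sigma$ of $\frac1mY'/Y$. For each $z\in\Sigma$ there is a Berkovich point $\zeta_z$ such that, for $s=\sum s_a$,
\begin{equation}\label{eq:theta}
\|s(\zeta_z)\|_v=\max_a\|s_a\|_v\,e^{-m\,d(z,a)^2/2},\qquad\|s(x)\|_v\leq\|s(\zeta_{\trop x})\|_v.
\end{equation}

\subsection{The Torsion Bound}

\begin{theorem}\label{Torsion}
The order of a torsion point on a $g$-dimensional abelian variety, both defined over an extension of $\bb{F}_p(t)$ of degree at most $D$, is bounded in terms of $p$, $g$ and $D$.
\end{theorem}

\begin{proof}
Applying Frobenius, we may assume the extension is separable. By Weil restriction and d\'evissage, we may assume that $A$ is simple over $\bb{F}_p(t)$. If its trace is nonzero, then the trace map is a purely inseparable isogeny \cite{Con06}, and the Weil bound applies. Otherwise the trace remains zero over $K_0=\ovl{\bb{F}}_p(t)$. So we may assume that $A$ is simple and traceless over $K_0$.

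\emph{Step 1: the global setting.} Fix an odd prime $\ell\neq p$. Then $A$ is semistable over $K=K_0(A[\ell])$, and $G=\operatorname{Gal}(K/K_0)$ has bounded order. For a place $v$ of $K$, let $i_v$ be the largest value of $v(\tau\pi_v-\pi_v)$ over non-trivial inertia elements $\tau$, and put $i_v=0$ if there are none. Set
$$w_v=\max\{i_v,1_S(v)\},\qquad\Delta=\sum_vw_v.$$
The Hurwitz formula gives $\kappa\leq\#G\cdot\Delta$. The isogeny of Proposition \ref{Szpiro} is canonical, so it descends to $K_0$. We may thus assume $h(A)=O(\Delta)$.

By Zarhin's trick, $Z=(A\times A^\vee)^4$ is principally polarized. The Hodge bundle is ample on the minimal compactification of the moduli space of level $\ell$ \cite[V.2]{FC90}. So the moduli space is covered by finitely many affine charts whose coordinates are ratios of modular forms. Hence $Z$, with a symmetric very ample $L$ coming from the polarization, is defined by boundedly many elements of height $O(\Delta)$. If $\Delta=0$, then $K=K_0$ and $Z$ is constant. So $\Delta\geq1$.

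Suppose the orders are unbounded, and take an ultraproduct. We get a point $P\in Z$ of infinite order. Let $X\neq0$ be the identity component of the closure of $\bb{Z}P$, and replace $P$ by a multiple lying in $X$. Let $\Gamma$ be the internal cyclic group it generates. A subvariety of $X$ of positive measure and least dimension is stable under a multiple of $P$, so it equals $X$. Thus Proposition \ref{Green} applies to $(X,[\ell],L)$, with $h=\Delta$. Note that $X$ is defined over $K_0$ and is, termwise, isogenous to a power of $A$. Put $n=\dim X$.

\emph{Step 2: the diameters $\rho_v$ of the skeleta satisfy $\sum\rho_v^2=O(\Delta)$.} Fix a nonzero $s\in R_1$. For a torsion point $x$ with $s(x)\neq0$, the product formula and \eqref{eq:theta} give $\sum_vd(\trop x,\Xi_1)^2=O(\Delta)$, where we average over the places above $v$. In each term of the ultraproduct, average this over $X[k]$ and let $k\to\infty$ with $p\nmid k$. By B\'ezout's theorem, $s$ vanishes at only $O(k^{2n-2})$ of these points. Hence
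$$\sum_v\int_{\Sigma_v}d(z,\Xi_1)^2\,dz=O(\Delta).$$
Multiplication by $\delta$ preserves Haar measure and maps $\Xi_1$ to a point. The mean distance to a point is at least $\rho_v/2$. So each integral is at least $\rho_v^2/4\delta^2$, as required.

We may therefore fix $M\geq1$ such that the set $S'$ of places with $w_v\geq1$ and $\rho_v^2\leq Mw_v$ has $\sum_{S'}w_v\geq\Delta/2$. Fix a multiple $c\geq64M$ of $\ell\cdot\#G$.

\emph{Step 3: for each $v\in S'$ there is a nonzero $s_v\in R_c\otimes\bb{C}_v$ with}
$$\|s_v(x)\|_v\leq e^{-w_v/2}\|s_v\|_v\quad\text{for all }x\in X(K_0).$$

Suppose first that $v\in S$ and $w_v=1$. Choose a nonzero $y\in Y$ with $|y|\leq2\sqrt M$. Since $\Xi_c$ is $\rho_v/c$-dense, some $a\in\Xi_c$ has $\langle y,a\rangle$ at distance at least $1/4$ from $\bb{Z}$. Then $d(a,\trop x)\geq1/(8\sqrt M)$, and any nonzero $s_v\in R_{c,a}$ will do.

Otherwise $w_v=i_v$, and either $v\notin S$ or $i_v\geq2$. Let $\tau$ attain $i_v$. In both cases some lift of $\tau$ acts on $T_\ell A$ non-trivially and with finite order. The same is then true on $T_\ell X$. By Minkowski's lemma, $\tau y\neq y$ for some $y\in X[\ell]$.

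The element $\tau$ acts semilinearly and isometrically on $H^0(X_{K_v},L^c)$. We claim that $\|\tau s-s\|_v=\|s\|_v$ for some $s\neq0$. If not, $\tau$ is congruent to the identity. Translation by $y$ lifts to a linear operator that scales the norm by a constant. Its commutator with $\tau$ is then a linear operator, congruent to the identity, that lifts translation by $\tau y-y$. But such a lift is not scalar and has scalar $\ell$-th power. So two of its eigenvalues differ by a non-trivial $\ell$-th root of unity, which is a contradiction.

Put $s_v=\tau s-s$. If $s(x)=a\xi$ with $\xi$ a $K_0$-basis of the fiber, then $s_v(x)=(\tau a-a)\xi$. We have $|\tau a-a|_v\leq e^{1-i_v}|a|_v$, which suffices when $i_v\geq2$. If $i_v=1$, then $v\notin S$ and all norms lie in $e^{\bb{Z}}$. As $\#G\mid c$, we may take $\|s\|_v=\|\xi\|_v=1$. Then $|\tau a-a|_v\leq e^{-1}$.

\emph{Step 4.} By \eqref{eq:theta} there is $a_v\in\Sigma_v$ with $\|s_v(\zeta_z)\|_v\geq\|s_v\|_ve^{-c\,d(z,a_v)^2/2}$ for all $z$. Let $U$ be the sum of the $R_{cj,a}$ with $d(a,a_v)^2\leq w_v/2c$. Every $u\in U$ attains its norm at one of the corresponding points $\zeta_a$. So $\|s_v^ju\|_v\geq e^{-jw_v/4}\|s_v\|_v^j\|u\|_v$, and Step 3 gives
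$$\|s_v^ju(x)\|_v\leq e^{-jw_v/4}\|s_v^ju\|_v\quad\text{for }x\in\Gamma.$$

A ball of radius $\eta\leq\rho_v$ in $\Sigma_v$ has measure at least $(\eta/\rho_v)^n$, and $\Xi_{cj}$ is $\rho_v/cj$-dense. So for large $j$, uniformly in $v\in S'$, we have $\dim U\geq(8cM)^{-n/2}\dim R_{cj}$. Apply Proposition \ref{Green} with $m=2cj$, $U_v=s_v^jU$ and $\Gamma_v=\Gamma$. It gives $j\Delta=O(\Delta\log j)$, which is false for large $j$.
\end{proof}

\section{Proofs of Theorems \ref{Main} and \ref{Main2}}

\begin{proof}[Proof of Theorem \ref{Main}]
By B\'ezout's theorem it suffices to bound the sizes of the rational preperiodic orbits. Suppose they are unbounded. Applying Frobenius, we may assume that the fields are separable over $\bb{F}_p(t)$. Their ultraproduct is a finite separable extension of $K^*$, and the Weil restriction of $\bb{P}^N$ to $K^*$ is a counterexample. Choose a minimal one, as in Section \ref{sec:minimal}.

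By Propositions \ref{Dichotomy} and \ref{Free}, some Galois cover $V$ has unramified jets. By Proposition \ref{Exceptional}, all of its ramification is exceptional. The same holds for the normalization of a component of $V$ over $\ovl{k}_1$, under an iterate of $f$. Theorem \ref{Structure} gives $V_0$, $G$, $g$ and $\alpha$ over $\ovl{k}_1$.

Choose $x\in\Gamma$ generic over $k_1$, lift it to $V_0$, and let $y\in G$ be its image under $\alpha$. By Proposition \ref{Transfer}, $y$ is $*$-preperiodic for $g$. So it is an ultraproduct of torsion points, defined over extensions of $\bb{F}_p(t)$ of bounded degree. Such fields contain boundedly many roots of unity. Together with Theorem \ref{Torsion}, this shows that $y$ has finite order. Hence $y$ is defined over $\ovl{k}_1$. This is impossible, since $x$ is generic and $\alpha$ is non-constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
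A finite set of preperiodic points is defined over some $K^{1/q}\simeq K$, so we may assume that it is defined over $K$. Write $K$ as the function field of a variety $T$ that is finite and flat of degree at most $D$ over an open subset $U\subseteq\bb{A}^r$. After shrinking $U$, the map $f$ extends over $T$ and the points extend to disjoint sections. Choose a point of $U(\bb{F}_p(t))$, specialize to a point of $T$ above it, and apply Theorem \ref{Main}.
\end{proof}

\end{document}
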